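\documentclass[11pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\FF}{{\mathcal{F}}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\conv}{conv}

\title{A subquadratic exponent in the $(p,q)$-theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Alon and Kleitman proved that a finite family of convex sets in $\R^d$ can be pierced by a bounded number of points if among every $p$ members some $d+1$ intersect. The best bound on this number in the literature is a power of $p$ with exponent $(1-o(1))d^2$. We lower the exponent to $O(d^{11/6})$. The proof does not pass through weak $\varepsilon$-nets. It rests on a new selection theorem for a point that depends on $d+1$ weakly dependent random variables.
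\end{abstract}

\section{Introduction}

Let $\FF$ be a finite family of at least $p$ nonempty convex sets in $\R^d$. A set of points is a \emph{transversal} of $\FF$ if it meets every member, and $\tau(\FF)$ is the least size of a transversal. The family has the \emph{$(p,q)$-property} if among every $p$ members some $q$ have a common point. The supremum of $\tau(\FF)$ over such families is the \emph{Hadwiger--Debrunner number} $\HD_d(p,q)$.

Alon and Kleitman~\cite{ak92} answered a question of Hadwiger and Debrunner~\cite{hd57} by showing that $\HD_d(p,q)$ is finite for $p\ge q\ge d+1$. In the basic case $q=d+1$ their bound is $p^{d^2+d}$, up to logarithmic factors. Keller, Smorodinsky and Tardos~\cite{kst18} reduced the exponent to $d^2$. Combined with Rubin's weak $\varepsilon$-nets~\cite{rubin21}, their method gives an exponent close to $d^2-d/2$; see~\cite{keller26,ks26}.

We show that the exponent is not quadratic. Most of the work goes into the following selection theorem. For a finitely supported measure $\nu$ on $\R^d$, let $\depth(z,\nu)$ be the least measure of a closed halfspace containing $z$. If a random point $x$ is given and $L$ is a random variable, then $\nu_L$ denotes the conditional distribution of $x$ given $L$.

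\begin{theorem}
\label{t:depth}
There is an absolute constant $C$ such that the following holds for every $d\ge2$ and every $B\ge B_0(d)$. Let $X=(X_0,\dots,X_d)$ be a random tuple with finitely many values such that, for some probability distributions $w_0,\dots,w_d$ and all $K_0,\dots,K_d$,
\begin{equation}
\label{e:density}
\Pr[X=(K_0,\dots,K_d)]\le B\,w_0(K_0)\cdots w_d(K_d).
\end{equation}
Let $x\in\R^d$ be a function of $X$. Then there are an index $i$ and a point $z\in\R^d$ with
\[
\EE\,\depth(z,\nu_{X_i})\ge B^{-Cd^{5/6}}.
\]
\end{theorem}

We apply it to a random intersecting $(d+1)$-tuple of sets and a point $x$ of their intersection. A fixed point argument then gives our main result.

\begin{theorem}
\label{t:hd}
There is an absolute constant $C'$ such that for every $d\ge 2$ there is $c_d$ with
\[
\HD_d(p,q)\le c_d\,p^{\,C'd^{11/6}}\qquad\text{for all } p\ge q\ge d+1.
\]
\end{theorem}

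\paragraph{Remarks.} The improvement concerns large $d$ and $q$ close to $d$, as the exponent in~\cite{kst18} for general $q$ is $d(q-1)/(q-d)$. Our proof uses a limit argument, so it gives no explicit value of $c_d$. We do not expect $11/6$ to be optimal.

The method of~\cite{ak92} finds a measure under which every set has mass at least $\varepsilon$ and then takes a weak $\varepsilon$-net~\cite{abfk92}. For $q=d+1$ it works with $\varepsilon$ of order $p^{-d}$~\cite{kst18}. A subquadratic exponent along this route would therefore need weak nets of size $\varepsilon^{-o(d)}$. We prove no such bound. Instead we use the intersecting tuples until the end of the argument.

By projection, Theorem~\ref{t:hd} also applies to lines. If $d\ge3$ and $\FF$ has only the $(p,d)$-property, then its members can be met by $c_{d-1}p^{C'd^{11/6}}$ lines of any prescribed direction.

\paragraph{Motivation and background.} Geometric transversal theory asks how local intersection conditions force small transversals; see the survey~\cite{bk22}. For transversals by lines, one approach goes through the topology of the space of transversals~\cite{cgh24}. Jiang and Tancer~\cite{jt26} showed that this space may have homology in arbitrarily high degree, which limits that approach in high dimension. For transversals by points there is no topological obstacle, and the problem is how the bounds grow with the dimension. This is the problem treated here; the construction of~\cite{jt26} is not used. Lower bounds on $\HD_d(p,q)$ have recently been improved in~\cite{ks26,bbz26,cgs26,keller26}.

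Several of our tools are borrowed. We use P\'or's universality theorem for Tverberg partitions~\cite{por18}, Kupavskii's bound on the VC-dimension of polytopes~\cite{kupavskii20}, and the standard theorems on $\varepsilon$-nets and $\varepsilon$-approximations~\cite{matousek02}. Our normalized information is a version of Hrushovski's coarse dimension~\cite{hrushovski13}. Lemma~\ref{l:labels} is in the spirit of expander decompositions and of Tao's entropy proof of the regularity lemma~\cite{tao06}, and it uses the argument behind Han's inequality. Lemma~\ref{l:cover} is a crude form of a shallow cutting. The way we eliminate one index at a time is related to the colorful Helly theorem of Lov\'asz; see~\cite{barany82}.

\section{Information and labels}
\label{s:info}

Sections~\ref{s:info} and~\ref{s:caps} prepare the proof of Theorem~\ref{t:depth}, which is completed in Section~\ref{s:proof}.

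\paragraph{The idea.} It suffices to produce a random point that is deep for some $X_i$ and carries little information about $X_i$. The Radon point of $d+2$ samples is deep, but that many samples carry too much information. Fewer samples suffice if they lie in a flat of small dimension, so we try to obtain one hyperplane from almost every other index. It turns out that almost every index uses up at least one dimension (Lemma~\ref{l:dimension}), while an index for which our points are not deep yields two hyperplanes (Lemma~\ref{l:two}). There is room for few such gains. When no gain is left, the required flat exists.

\paragraph{Conventions.} Fix $d$ and set $V:=\{0,\dots,d\}$, $a:=\lceil d^{1/6}\rceil$, $\kappa:=1/a$ and $\alpha:=Cd^{5/6}$. The notation $O(\cdot)$ hides only absolute constants, and $C$ is large compared to them. We write $S+i$ and $S-i$ for $S\cup\{i\}$ and $S\setminus\{i\}$, and $X_S$ for $(X_i)_{i\in S}$.

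Assume that Theorem~\ref{t:depth} fails for this $d$. Then there is a sequence of instances with $B\to\infty$ and
\begin{equation}
\label{e:hard}
\EE\,\depth(z,\nu_{X_i})<B^{-\alpha}\qquad\text{for all } i\in V \text{ and } z\in\R^d.
\end{equation}
All objects below are sequences indexed by these instances, and limits are taken along a fixed nonprincipal ultrafilter. A \emph{fixed} or \emph{bounded} quantity does not depend on the instance, though it may depend on $d$. An event is \emph{positive} if its probability has a positive limit, and it holds \emph{almost surely} (a.s.) if the limit is $1$. A random variable with boundedly many values is constant on some positive part of any positive event.

A \emph{level} is a sequence of integers $m\to\infty$ with $m=B^{o(1)}$. We often use the following diagonal principle. If an event depending on $m$ has limit probability at least $\eta$ for every fixed $m$, then the same is true for some level $m$, which can be taken below any given level.

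We freely extend the probability space, always keeping it finite. \emph{Copies given $G$} are repetitions of the whole experiment that share the value of $G$ and are conditionally independent given it. We mark them by superscripts and identify the first copy with the original.

\paragraph{Information.} For a random variable $Y$, let $h(Y)$ be minus the base $B$ logarithm of the probability of the value taken by $Y$. So $h(Y)$ is a random variable, and $\EE\, h(Y)$ is the Shannon entropy. We define $h(Y\mid Z)$, $I(Y;Z)$ and $I(Y;Z\mid W)$ from $h$ by the usual formulas. We write $f\lesssim g$ if $f\le g+\delta$ a.s.\ for every fixed $\delta>0$.

We have $\EE\, B^{-I(Y;Z\mid W)}\le1$, and hence $I(Y;Z\mid W)\gtrsim0$. Consequently, the usual Shannon inequalities hold for these random variables with $\lesssim$ in place of $\le$. If $Y$ has $B^{o(1)}$ values, then $h(Y)\lesssim0$. Conditioning on a positive event $A$ changes $h(Y)$ by $\log_B(\Pr[A]/\Pr[A\mid Y])$, which tends to $0$ in probability on $A$.

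\begin{lemma}
\label{l:J}
After conditioning on a positive event, there is a partition $V=J\cup U$ with $|J|\le2a$ such that $I(X_l;X_{U+i-l})\lesssim\kappa$ for all $l\in U$ and $i\in V$. Moreover, $I(X_i;X_{V-i})\lesssim1$ for all $i\in V$.
\end{lemma}

\begin{proof}
Let $g(S):=\sum_{i\in S}h(X_i)-h(X_S)$. The ratio of $w_i(X_i)$ to the probability of the value $X_i$ has expectation at most $1$. Thus~\eqref{e:density} gives $g(V)\lesssim1$, which implies the last claim. Let $U$ minimize
\[
f(S):=2g(S)+\sum_{i\notin S}I(X_i;X_S)+\kappa|V\setminus S|,
\]
and condition on a positive event on which $U$ is constant. With $J:=V\setminus U$ we get $\kappa|J|\lesssim f(U)\le f(V)\lesssim2$. For $l\in U$,
\[
0\ge f(U)-f(U-l)=I(X_l;X_{U-l})+\sum_{i\in J}I(X_l;X_i\mid X_{U-l})-\kappa,
\]
and the chain rule finishes the proof.
\end{proof}

From now on we work with the conditioned distribution. Both~\eqref{e:density} and~\eqref{e:hard} remain true up to a bounded factor. In particular, $\EE\, I(X_i;X_{V-i})\le\EE\, g(V)\le1+o(1)$.

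A set $S\subseteq V$ is \emph{admissible} if $|S\cap J|\le1$, and then we write $S^+:=S\cup U$. We next refine each $X_S$ so that its level sets have an expansion property.

\begin{lemma}
\label{l:labels}
There are functions $G_S$ of $X$, one for each admissible $S$, such that $G_S$ determines $X_S$ and all $G_{S'}$ with $S'\subseteq S$, and such that the following holds with $L_i:=G_{\{i\}}$ and $L_S:=(L_i)_{i\in S}$.
\begin{enumerate}[(i)]
\item For all $i\in V$ we have $\EE\, h(L_{V-i}\mid X_{V-i})\le1$. On a positive event $A_0$, for all admissible $S$, all $l\in S\cap U$ and all $i\in V$,
\[
h(G_S\mid X_S)\lesssim(|U\setminus S|+1)\kappa,\qquad I(X_l;G_{S-l})\lesssim2\kappa,\qquad I(X_i;L_{V-i})\lesssim2.
\]
\item There is a fixed $c>0$ with this property. Let $S$ be admissible with $U\not\subseteq S$, and for each $l\in U\setminus S$ let $Y_l$ be an event determined by $G_{S^+-l}$. Then
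\[
\Pr\Big[\bigcap_lY_l\Bigm|G_S\Big]\le\Big(e\max_l\Pr[Y_l\mid G_S]\Big)^{1+c}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider all systems $(G_S)$ with the stated monotonicity in which $G_S$ is a function of $X_{S^+}$. The \emph{loss} of a system is
\[
\lambda:=\sum_T\sum_{l\in U}h(G_{T-l}\mid X_{T-l})\ge0,
\]
where $T$ runs over the at most $d+2$ admissible sets containing $U$. For $T=S^+$, with sums over $l\in U\setminus S$,
\begin{equation}
\label{e:han}
\begin{split}
h(G_S\mid X_S)&=h(X_T\mid X_S)-h(X_T\mid G_S)\\
&\lesssim\sum_l\big(h(X_l)-h(X_l\mid G_{T-l})\big)\lesssim\sum_lI(X_l;X_{T-l})+\lambda.
\end{split}
\end{equation}
The same inequalities hold in expectation. For a large fixed $\Lambda$, choose a system maximizing
\[
\sum_S\EE\, h(G_S\mid X_S)-\Lambda\,\EE\lambda.
\]
The system $G_S=X_S$ has value $0$. So~\eqref{e:han} gives $\Lambda\,\EE\lambda\le2^{d+1}(2d+2+\EE\lambda)$, and we may take $\Lambda$ so that $\EE\lambda\le\kappa/2$. Let $A_0:=\{\lambda\le\kappa\}$. The quantity $h(L_{V-i}\mid X_{V-i})$ vanishes for $i\in J$. For $i\in U$ it is $\lesssim\lambda$, and its expectation is at most $\EE\lambda$. Now (i) follows from~\eqref{e:han} and Lemma~\ref{l:J}.

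For (ii), fix a value $\gamma$ of $G_S$. Let $u$ be the conditional probability of $\bigcap Y_l$, which we may assume positive, and let $v$ be the maximum in the statement. The indicator $Z$ of $\bigcap Y_l\cap\{G_S=\gamma\}$ is a function of $X_{S^+}$. Adjoining $Z$ to $G_{S'}$ for all admissible $S'\supseteq S$ gives another system. By maximality,
\[
\EE\, h(Z\mid G_S)\le\Lambda(d+2)\sum_{l\in U\setminus S}\EE\, h(Z\mid G_{S^+-l}).
\]
The binary entropy of $t$ is concave and lies between $t\ln(1/t)$ and $t\ln(e/t)$. Since $Z$ vanishes outside $Y_l$, we obtain $u\ln(1/u)\le Mu\ln(ev/u)$ with $M:=\Lambda(d+1)(d+2)$. Hence $u\le(ev)^{M/(M-1)}$.
\end{proof}

For admissible $S$ and $i\in S$, the \emph{$i$-cost} of a random point $z$ \emph{over $S$} is $I(X_i;z,L_{S-i})$. It does not increase, in the sense of $\lesssim$, when $S$ shrinks.

Let $L$ be $X_i$ or $L_i$. An \emph{$L$-cap} is a random open or closed halfspace $\Phi$ with $\EE\,\nu_L(\Phi)\to0$. A random point is \emph{$L$-shallow} on an event $A$ if it lies in an $L$-cap a.s.\ on $A$. For $L=L_i$ we say \emph{$i$-cap} and \emph{$i$-shallow}.

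\begin{lemma}
\label{l:cost}
Let $A\subseteq A_0$ be an event and let $z$ be a random point.
\begin{enumerate}[(i)]
\item Suppose that $z$ has $i$-cost $\lesssim\gamma$ over $S$ on $A$. Let $z'$ be a function of $L_{S-i}$ and of copies $z^1,\dots,z^k$ given $G_S$, with $k$ fixed. Then on $A^1\cap\dots\cap A^k$ the $i$-cost of $z'$ over $S$ is $\lesssim k\big(\gamma+(|U\setminus S|+1)\kappa\big)$.
\item If $I(X_i;z)\lesssim\alpha/2$ on $A$, then $z$ is both $X_i$-shallow and $i$-shallow on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Z^s:=(z^s,L_{S-i})$. By conditional independence,
\[
I(X_i;Z^1,\dots,Z^k)\lesssim I(X_i;X_{S-i})+\sum_sI(G_S;Z^s\mid X_{S-i}).
\]
Each term of the sum is $\lesssim I(X_i;Z^s)-I(X_i;X_{S-i})+h(G_S\mid X_S)$.

(ii) Average~\eqref{e:hard} over a point distributed as $z$ and independent of $X_i$. This shows that the expectation of $B^{-I(X_i;z)}\depth(z,\nu_{X_i})$ is at most a bounded multiple of $B^{-\alpha}$. We also have
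\[
\depth(z,\nu_{X_i})\ge B^{-h(L\mid X_i)}\depth(z,\nu_L),
\]
and $h(L\mid X_i)\lesssim(d+2)\kappa\le\alpha/4$ on $A_0$. Thus $\depth(z,\nu_L)\to0$ in probability on $A$.
\end{proof}

\section{Caps and hyperplanes}
\label{s:caps}

\paragraph{Avoiding caps.} Let $G$ be a random variable that determines $L$. We say that $z$ \emph{avoids $L$-caps given $G$} on $A$ if $\Pr[A,\ z\in\Phi]\to0$ for every $L$-cap $\Phi$ determined by $G$. Choosing the worst halfspace for each value of $G$, we see that this is equivalent to
\begin{equation}
\label{e:avoid}
\EE\,\max\big\{\Pr[A,\ z\in\Phi\mid G]\colon\nu_L(\Phi)\le\eta\big\}\to0\qquad\text{whenever }\eta\to0.
\end{equation}
A point can be shallow and still avoid caps. An example is a uniform random vertex of a large convex polygon.

\begin{observation}
\label{o:avoid}
Avoidance is preserved if we shrink $A$, or if we replace $G$ by a function of $G$ that determines $L$. It passes to any point in the convex hull of boundedly many copies of $z$, on the event that all the copies lie in $A$, provided that the copies share the value of $G$.
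\end{observation}

\begin{proof}
The first sentence is immediate. For the second, a halfspace that meets the convex hull contains one of the copies.
\end{proof}

\begin{lemma}
\label{l:cover}
Let $\mu$ be a finitely supported measure on $\R^d$ of mass at most $1$, and let $m\ge2$. There is a family $\CC_m(\mu)$ of at most $m^{b}$ open halfspaces, where $b$ depends only on $d$, with two properties. Each member has measure at most $3/m$, and each halfspace of measure at most $1/m$ is covered by at most $d+1$ members.
\end{lemma}

\begin{proof}
Take a weighted set $N$, of size polynomial in $m$, that approximates $\mu$ on halfspaces within $1/m$. As $\Phi$ runs over the halfspaces of measure at most $1/m$, there are polynomially many polytopes $\conv(N\setminus\Phi)$. Write each of them as an intersection of polynomially many closed halfspaces, and put the complements into $\CC_m(\mu)$. Such a complement meets $N$ only inside $\Phi$, so it has measure at most $3/m$. Since $\Phi$ misses the polytope, Helly's theorem gives the covering.
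\end{proof}

Fix a simplex containing all values of $x$ in its interior. Consider the arrangement of its facet hyperplanes and of the boundaries of the members of $\CC_k(\nu_{L_i})$ for $2\le k\le m$. Let $C_i^m(z)$ be the closure of the face that contains $z$. If $m$ is a level, then this face is specified by $L_i$ and an index with $B^{o(1)}$ values. We say that $z'$ \emph{follows $z$ for $i$} on $A$ if, for every fixed $m$, we have $z'\in C^m_i(z)$ a.s.\ on $A$. This relation is transitive.

\begin{lemma}
\label{l:follow}
If on $A$ the point $z$ avoids $i$-caps given $G$ and $z'$ follows $z$ for $i$, then $z'$ avoids $i$-caps given $G$ on $A$.
\end{lemma}

\begin{proof}
Let $\Phi$ be an $i$-cap determined by $G$. For some level $m$, a.s.\ we have $\nu_{L_i}(\Phi)\le1/m$ and, on $A$, also $z'\in C^m_i(z)$. Cover $\Phi$ by at most $d+1$ members of $\CC_m(\nu_{L_i})$. They are $i$-caps determined by $G$. They are open, so any of them that contains $z'$ also contains $z$.
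\end{proof}

\paragraph{Deep points from few samples.} P\'or~\cite[Theorem~1.6 and the paragraph after it]{por18} proved that every large enough set in strong general position in $\R^k$ contains $k+2$ points whose Radon point lies in the convex hull of $k+1$ other points. By continuity, ordinary general position suffices. Every long sequence in $\R^s$ has a long subsequence that is in general position in a flat of some dimension $k\le s$. (For $k=0$ this is a constant subsequence, and the Radon point of two equal points is that point.) Hence there is $M(s)$ such that every sequence of $M(s)$ points in $\R^s$ has at most $s+2$ terms whose Radon point lies in the convex hull of the other terms.

\begin{lemma}
\label{l:radon}
Let $z$ avoid $L$-caps given $G$ on a positive event $A$. Suppose that any $M(s)$ copies of $z$ given $G$ a.s.\ lie in a common $s$-flat when all the copies lie in $A$. Then for some $k\le s+2$ there is a function of $z^1,\dots,z^k$ that is not $L$-shallow on $A^1\cap\dots\cap A^k$.
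\end{lemma}

\begin{proof}
By Jensen's inequality, all $M(s)$ copies lie in $A$ on a positive event. By symmetry, for some $k\le s+2$ and on a positive part of this event, the Radon point $\rho$ of $z^1,\dots,z^k$ lies in the convex hull of the other copies. Suppose that $\rho$ is shallow. Then it lies in an $L$-cap $\Phi$ determined by the first $k$ copies of the experiment. So on a positive event some later copy lies in $A$ and has its point in $\Phi$. That copy is independent of $\Phi$ given $G$, which contradicts~\eqref{e:avoid}.
\end{proof}

\paragraph{One dimension for each index.} The next lemma replaces indices by hyperplanes until every remaining index is redundant.

\begin{lemma}
\label{l:pin}
Let $T\subseteq V$. Suppose that on a positive event $A$ the point $z$ lies in a random flat $W_0$ of fixed dimension. Then there are a positive event $A'\subseteq A$, a partition $T=E\cup R$, hyperplanes $H_l$ determined by $L_l$ for $l\in E$, and a random point $z'$ on the same probability space, such that on $A'$:
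\begin{enumerate}[(i)]
\item $z'$ lies in $W:=W_0\cap\bigcap_{l\in E}H_l$, and $\dim W=\dim W_0-|E|$;
\item $z'$ follows $z$ for every $i\in R$;
\item for every $i\in R$, every level $m$ and every fixed $k$, a.s.\ $W\cap\bigcap_{l\in R-i}C^m_l(z')\subseteq C_i^k(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (i) and (ii) hold for $E=\emptyset$ and $z'=z$. Choose data satisfying them with $|E|$ largest. If (iii) fails, then on a positive event the set on the left contains a point $u\notin C^k_i(z')$. Some hyperplane of the arrangement defining $C_i^k$ meets the segment $z'u$ in exactly one point. There are boundedly many such hyperplanes, so on a positive part of the event we can use a single hyperplane $H_i$ determined by $L_i$. The intersection point follows $z'$ for all $l\in R-i$. Hence we can move $i$ to $E$, a contradiction.
\end{proof}

\begin{lemma}
\label{l:dimension}
Let $S$ be admissible and $T\subseteq S\cap U$. Suppose that on a positive event $A\subseteq A_0$ the point $z$ avoids $l$-caps given $L_l$ for every $l\in T$, and lies in an $s$-flat determined by $G_{S\setminus T}$. Then $s\ge|T|$.
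\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:pin}. If $s<|T|$, there is some $i\in R$. Take any level $m$, and choose a point $u$ in the set on the left of (iii) as a function of this set. Then $u$ follows $z$ for $i$, so it avoids $i$-caps given $L_i$. An $X_i$-cap determined by $X_i$ is an $i$-cap. Thus $u$ also avoids $X_i$-caps given $X_i$.

The point $u$ is a function of $G_{S-i}$ and of an index with $B^{o(1)}$ values, so $I(X_i;u)\lesssim2\kappa$ on $A'$. Lemma~\ref{l:radon}, with $G=L=X_i$ and the flat $\R^d$, gives a point $\rho$ that is not $X_i$-shallow. By conditional independence, $I(X_i;\rho)\lesssim2(d+2)\kappa$ on its event. This contradicts Lemma~\ref{l:cost}(ii).
\end{proof}

\paragraph{Two dimensions from shallow points.} Shallow points that avoid caps behave like the vertices of a polygon. We show that their convex hull meets a flat of codimension two that depends only on $L_j$.

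\begin{lemma}
\label{l:two}
Let $j\in S'\subseteq S$, where $S$ is admissible and $S\setminus S'\subseteq U$. Suppose that on a positive event $A$ the point $z$ is $j$-shallow and avoids $j$-caps given $G_{S'}$. Then there are a set $S''$ with $S'\subseteq S''\subseteq S$ and $|S\setminus S''|\le1$, and an affine map $\psi\colon\R^d\to\R^2$ determined by $L_j$, with the following property. On a positive event, four copies given $G_{S''}$ lie in $A$, the map $\psi$ sends the affine hull of $z^1,\dots,z^4$ onto $\R^2$, and $\psi$ has a zero in their convex hull.
\end{lemma}

\begin{proof}
\emph{Step 1.} We find a fixed $c_0>0$ such that for every fixed $\delta>0$ the following holds. There are a fixed $m$, a set $S''$ as in the statement, and an event $A'\subseteq A$ of probability at least $c_0$, such that every outcome in $A'$ has a halfspace $\Psi\in\CC_m(\nu_{L_j})$ that contains $z$ and satisfies
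\begin{equation}
\label{e:light}
\Pr[A',\ z\in\Psi\mid G_{S''}]<\delta.
\end{equation}
Here $\Psi$ is treated as a constant inside the probability.

Let $k>1/\delta$ be large and fixed, and let $\mu(\cdot):=\Pr[A,\ z\in\cdot\mid G_{S'}]$. Call a value of $G_{S'}$ \emph{good} if all members of $\CC_m(\nu_{L_j})$ have $\mu$-measure at most $1/k$. By~\eqref{e:avoid} and the diagonal principle, for some fixed $m$ the value is good with probability at least $1-1/k$. As $z$ is shallow, it lies in a member of $\CC_m(\nu_{L_j})$ a.s.\ on $A$. Let $A_{(0)}$ be the part of $A$ where both of these things happen. If $S'=S$, take $A':=A_{(0)}$.

Otherwise, let $A_{(t+1)}$ consist of the outcomes in $A_{(t)}$ for which
\[
\Pr[A_{(t)},\ z\in\Psi\mid G_{S-l}]\ge\delta
\]
holds for all $l\in U\setminus S'$ and all $\Psi\in\CC_m(\nu_{L_j})$ containing $z$. Condition on a good value of $G_{S'}$. Every $\Psi\in\CC_m(\nu_{L_j})$ is contained in a union $\Gamma$ of $d+1$ members of $\CC_k(\mu)$, and there are at most $k^{b(d+1)}$ such unions. Define
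\[
Y_0(\Gamma):=A\cap\{z\in\Gamma\},\qquad Y_{t+1}(\Gamma):=\bigcap_{l\in U\setminus S'}\big\{\Pr[Y_t(\Gamma)\mid G_{S-l}]\ge\delta\big\}.
\]
By induction, $A_{(t)}\cap\{z\in\Psi\}\subseteq Y_t(\Gamma)$ whenever $\Psi\subseteq\Gamma$. Let $u_t$ be the conditional probability of $Y_t(\Gamma)$. Then $u_0\le3(d+1)/k$. Markov's inequality and Lemma~\ref{l:labels}(ii), applied to $S'$, give $u_{t+1}\le(eu_t/\delta)^{1+c}$.

Fix $t_0$, independently of $\delta$, with $(1+c)^{t_0}>b(d+1)$. A union bound over $\Gamma$ shows that $\Pr[A_{(t_0)}]$ is as small as we like when $k$ is large. So for some $t<t_0$ and some $l$, the outcomes of $A_{(t)}$ that violate the condition for $l$ have probability at least $\Pr[A]/(2t_0(d+1))$. They form the required event $A'$, with $S'':=S-l$.

\emph{Step 2.} Let $M$ be such that every $4$-coloring of the triples of an $M$-element set has a monochromatic subset of size $d+3$. Put $\delta:=c_0^{M+1}/(2(M+1)^2)$ and take $M+1$ copies given $G_{S''}$. By~\eqref{e:light}, with probability at least $c_0^{M+1}/2$ they all lie in $A'$ and no point $z^s$ lies in the halfspace of another copy. We fix the indices of these halfspaces and shrink the halfspaces slightly. This gives affine functions $f_1,\dots,f_M$, determined by $L_j$, such that on a positive event
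\[
f_s(z^s)<0\qquad\text{and}\qquad f_s(z^t)>0\quad\text{for all } t\ne s.
\]
Let $q_s$ be the zero of $f_s$ on the segment $z^sz^{M+1}$. All the other functions are positive at $q_s$.

Fix a nontrivial linear dependence for every $d+2$ of the functions. List the absolute values of the ratios of two nonzero coefficients within these dependences. The list has bounded length and is determined by $L_j$. Say that $f_s$ and $f_t$ are \emph{tied} at $q$ if $f_s(q)/f_t(q)$ is within a factor $d+1$ of a listed number. Among any $d+2$ functions that are positive at $q$, two are tied at $q$. Indeed, the two terms of their dependence that are largest in absolute value differ by a factor of at most $d+1$.

Color a triple $r<s<t$ according to whether $f_s,f_t$ are tied at $q_r$ and whether $f_r,f_s$ are tied at $q_t$. In a monochromatic set of size $d+3$ both answers are yes, as we see by considering its first and its last element. On a positive event we can fix such a triple, say $1,2,3$, and the positions of the two listed numbers. We rescale $f_1$ and $f_3$ by these numbers. The values of $(f_1,f_2,f_3)$ at $q_1,q_2,q_3$ are then positive multiples of
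\[
(0,1,\sigma),\qquad(\theta,0,1-\theta),\qquad(\sigma',1,0),
\]
where $\sigma,\sigma'\in[1/(d+1),d+1]$ and $\theta\in[0,1]$. The determinant is $\theta\sigma+(1-\theta)\sigma'\ge1/(d+1)$. By compactness, the open cone spanned by the three vectors contains one of boundedly many fixed vectors. On a positive event it contains the same vector $v$.

Let $\psi$ be the composition of $(f_1,f_2,f_3)$ with a linear map onto $\R^2$ whose kernel is spanned by $v$. Then $\psi(q_1),\psi(q_2),\psi(q_3)$ form a triangle with $0$ in its interior. Only the copies $1$, $2$, $3$ and $M+1$ are involved.
\end{proof}

\section{Proof of Theorem~\ref{t:depth}}
\label{s:proof}

\paragraph{A point of small cost.} The point $x$ avoids $i$-caps given $L_i$ for every $i$, but its costs may be large. We first replace it by a cheaper point.

\begin{lemma}
\label{l:y}
There are a partition $V=E\cup R$ with $R\ne\emptyset$, hyperplanes $H_l$ determined by $L_l$ for $l\in E$, a random point $y$, and a positive event $A_1\subseteq A_0$ on which the following holds. The hyperplanes $H_l$ contain $y$ and have independent normals. For every $i\in R$, the point $y$ follows $x$ for $i$ and $I(X_i;y,L_{V-i})\lesssim3$.
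\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:pin} to $x$ with $A=A_0$, $T=V$ and $W_0=\R^d$. We get $A'$, $E$, $R$, $W$ and a function $x'$ of $X$. Since $|E|\le d$, the set $R$ is nonempty. In the rest of this proof we condition on $A'$.

Take a level $m$. For $i\in R$, let $Q_i$ consist of $L_{V-i}$ and the cells $C^m_l(x')$ with $l\in R-i$. An \emph{$i$-step} resamples $X$ conditionally on $Q_i$. It preserves the distribution of $X$, the value of $L_E$ and the flat $W$. Start from $X$, make $t$ steps with independent uniform indices from $R$, and then make one $i$-step for each $i\in R$ in a fixed order. Let $y_t$ be the final value of $x'$.

For fixed $t$, the point $y_t$ follows $x'$ for all $i\in R$. To see this, let $N^k:=W\cap\bigcap_{l\in R}C_l^k(x')$ for a level $k\le m$. An $i$-step does not change $W\cap\bigcap_{l\in R-i}C_l^k(x')$. By Lemma~\ref{l:pin}(iii) there is thus a level $k'\le k$ such that a.s.\ the new set $N^k$ is contained in the old set $N^{k'}$. We apply this to the boundedly many steps in reverse order.

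It remains to choose $t$. Let $\iota_t:=\EE\, I(X;y_t\mid L_E)$. For $t=0$ every coordinate in $R$ is resampled exactly once. The final state therefore has entropy at least $\sum_{i\in R}\EE\, h(X_i\mid Q_i)$ given $X$, and at most $\sum_{i\in R}\EE\, h(X_i)$ given $L_E$. Thus $\iota_0\le\sum_{i\in R}\EE\, I(X_i;Q_i)$. This is bounded, by~\eqref{e:density}, Lemma~\ref{l:labels}(i) and the positivity of $A'$. Conditioning on the index of the first step and using the data processing inequality, we get
\[
\iota_{t+1}\le\frac1{|R|}\sum_{i\in R}\EE\, I(Q_i;y_t\mid L_E)=\iota_t-\frac1{|R|}\sum_{i\in R}\EE\, I(X;y_t\mid Q_i).
\]
So for some fixed $t$ the last sum is at most $1/4$. Put $y:=y_t$. The negative part of $I(X;y\mid Q_i)$ has expectation $o(1)$. By Markov's inequality, there is a positive event $A_1$ on which $I(X;y\mid Q_i)\le1$ for all $i\in R$. On this event $I(X_i;y,L_{V-i})\lesssim I(X_i;Q_i)+1\lesssim3$. Finally, define $y$ arbitrarily outside $A'$. The estimate persists when we undo the conditioning.
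\end{proof}

We keep $E$, $R$, $H_l$ and $y$ for the rest of the section and write $W_S:=\bigcap_{l\in E\cap S}H_l$. By Lemma~\ref{l:follow}, on $A_1$ the point $y$ avoids $i$-caps given $L_i$ for every $i\in R$.

\paragraph{Sections.} Let $S$ be admissible, let $P\subseteq S\cap R$ satisfy $S\setminus P\subseteq U$, and let $\varphi\colon\R^d\to\R^r$ be an affine map determined by $L_P$. We call $(S,P,\varphi)$ a \emph{section on} an event $A\subseteq A_1$ if the following holds on a positive event for $r+1$ copies given $G_S$:
\[
\text{all copies lie in }A,\qquad\varphi(W_S)=\R^r,\qquad0\in\varphi(\conv\{y^1,\dots,y^{r+1}\}).
\]
The section has \emph{rank} $r$ and \emph{size} $|U\setminus S|+|P|$. Its \emph{point} is a zero $z$ of $\varphi$ in this convex hull, chosen as a function of $\varphi$ and the points $y^s$, and considered on this event.

A \emph{cut by} $j\in R$ is the following operation on $(S,P,\varphi,z)$. We pass to a set $S''$ with $P+j\subseteq S''\subseteq S$ and take boundedly many copies of $z$ given $G_{S''}$. We also take an affine map $\psi$ determined by $L_j$. On a positive event, on which all copies lie in the event of $z$, the map $\psi$ must be surjective on the affine hull of the copies and have a zero $z'$ in their convex hull. The result is $(S'',P+j,(\varphi,\psi),z')$, where $z'$ is chosen as a function of $L_j$ and the copies of $z$. Lemma~\ref{l:two} provides cuts that raise the rank by two.

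\begin{lemma}
\label{l:sections}
\begin{enumerate}[(i)]
\item The rank of a section is less than $2a$ plus its size.
\item Boundedly many successive cuts turn a section on $A$ into a section on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply Lemma~\ref{l:dimension} to the point of the section, with $T=(S\cap R)\setminus P$ and the flat $W_S\cap\varphi^{-1}(0)$. The avoidance hypothesis holds by Observation~\ref{o:avoid}. We get $d-|E\cap S|-r\ge|S\cap R|-|P|$, that is, $r<|V\setminus S|+|P|$.

(ii) In a cut, the copies of $z$ lie in $W_{S''}\cap\varphi^{-1}(0)$, and $\varphi$ is surjective on $W_{S''}$. Hence $(\varphi,\psi)$ is surjective on $W_{S''}$. Let $(S,P,\varphi)$ now denote the final triple. On a positive event, $0$ lies in the convex hull of the $\varphi$-images of a bounded number $k$ of instances of $y$, all coming from $A$. Each instance has the same joint distribution with $G_S$ as the original.

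This event has conditional probability at least some fixed $\eta>0$ for a positive set of values of $G_S$. For these values, every closed halfspace $\Gamma\ni0$ of $\R^r$ satisfies $\Pr[A,\ \varphi(y)\in\Gamma\mid G_S]\ge\eta/k$. By the $\varepsilon$-net theorem, boundedly many copies given $G_S$ hit all these ranges with probability at least $1/2$. In that case the copies lying in $A$ have $0$ in the convex hull of their images. Carath\'eodory's theorem and symmetry reduce the number of copies to $r+1$.
\end{proof}

We will repeatedly use a dichotomy that comes straight from the definition. On a positive event, a point either avoids $i$-caps given $G$, or it lies in a single $i$-cap determined by $G$ on a positive part of the event. Both alternatives persist when the event shrinks further.

\begin{lemma}
\label{l:directions}
There are a positive event $A_2\subseteq A_1$ and sets $D_i\subseteq U-i$ for $i\in R$, with $|D_i|\le2a$, such that on $A_2$ the point $y$ avoids $i$-caps given $G_{(U+i)\setminus D_i}$.
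\end{lemma}

\begin{proof}
We treat the indices one at a time, shrinking the event each time. Suppose that for some $i$ no positive part of the current event works with any set $D_i$. Then there is a positive part $A$ such that, for every $D\subseteq U-i$ with $|D|\le2a$, the point $y$ lies on $A$ in an $i$-cap determined by $G_{(U+i)\setminus D}$.

For $k=0,\dots,2a+1$ we construct a section $((U+i)\setminus D,\{i\},\varphi)$ on $A$ of rank $2k$ with $|D|\le k$. The case $k=0$ is trivial. If $k\le2a$, then the point of the section lies in the cap belonging to $D$, so it is $i$-shallow. It also avoids $i$-caps given $L_i$. Lemma~\ref{l:two} with $S'=\{i\}$ and Lemma~\ref{l:sections}(ii) give the next section. For $k=2a+1$ we contradict Lemma~\ref{l:sections}(i).
\end{proof}

\paragraph{A best section.} An index is \emph{popular} if it belongs to more than $\sqrt d$ of the sets $D_i$. There are $O(a\sqrt d)$ popular indices. Among the sections $(S,P,\varphi)$ on $A_2$ with $S\subseteq U$ and with no popular index in $P$, choose one that maximizes
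\[
\text{rank}-\tfrac65\cdot\text{size}.
\]
The section with $S=U$, $P=\emptyset$ and rank $0$ has value $0$. By Lemma~\ref{l:sections}(i), the chosen section has size at most $10a$ and rank at most $12a$. Let $z$ be its point and $A$ the event of this point. Define
\[
T:=\{j\in(S\cap R)\setminus P\colon j\text{ is not popular and }D_j\cap P=\emptyset\}.
\]
Since $P$ contains no popular index, $|R\setminus T|=O(a\sqrt d)$. For every $j\in T$, the point $z$ avoids $j$-caps given $G_{S\setminus D_j}$, and by Lemma~\ref{l:cost}(i) it has $j$-cost $O(a)$ over $S$. Below we cut it at most twice by indices other than $j$, each time with at most four copies. The $j$-cost then remains $O(a)$, so the resulting points are $j$-shallow by Lemma~\ref{l:cost}(ii).

Suppose that $|T|\le1$, so that $|R|=O(a\sqrt d)$. Take $i\in R$ and $S':=(U+i)\setminus D_i$. On $A_2$ the point $y$ avoids $i$-caps given $G_{S'}$ and lies in the flat $W_{S'}$, which has dimension $O(a\sqrt d)$. Lemma~\ref{l:radon} gives a point that has $i$-cost $O(a\sqrt d)$ and is not $i$-shallow. This is a contradiction, so $|T|\ge2$.

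We shrink $A$ so that for every $j\in T$ and every $l\in S\setminus(P+j)$, on all of $A$, the point $z$ either avoids $j$-caps given $G_{S-l}$ or lies in a $j$-cap determined by $G_{S-l}$. In the first case we say that $l$ \emph{frees} $j$.

\begin{lemma}
\label{l:best}
\begin{enumerate}[(i)]
\item Every $j\in T$ is freed by some index.
\item No index frees two different members of $T$.
\item Let $l$ free $i\in T$, and let $j\in T\setminus\{i,l\}$ satisfy $i\notin D_j$. Let $f$ be an affine function determined by $L_j$. Then for two copies given $G_{S-l}$, the numbers $f(z^1)$ and $f(z^2)$ have the same sign a.s.\ on $A^1\cap A^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case a failure yields a better section, by Lemma~\ref{l:sections}(ii). Avoidance passes to the points obtained from cuts by Observation~\ref{o:avoid}.

(i) Suppose that no index frees $j$. Cut by $j$, using Lemma~\ref{l:two} with $S'=S\setminus D_j$, and let $S''$ be the resulting set. The point $z$ lies in a $j$-cap determined by $G_{S''}$, and so does the new point. The new point is therefore $j$-shallow, and we can cut by $j$ once more with the same $S'$. The rank grows by $4$ and the size by at most $3$.

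(ii) Suppose that $l$ frees both $i$ and $j$. Apply Lemma~\ref{l:two} with $S-l$ in the place of both $S$ and $S'$, and cut by $j$. The new point is $i$-shallow because of its cost, so we can cut it by $i$ in the same way. The rank grows by $4$ and the size by $3$.

(iii) Suppose that the signs differ on a positive event. After adding a small constant to $f$, they are strictly opposite on a positive event. Then $f$ defines a cut by $j$ with the set $S-l$, which raises the rank by $1$. By (ii), $l$ does not free $j$. So the new point lies in a $j$-cap determined by $G_{S-l}$, and we can cut it by $j$ using Lemma~\ref{l:two} with $S'=(S-l)\setminus D_j$. The resulting set $S''\subseteq S-l$ contains $i$. The resulting point is $i$-shallow because of its cost, and it avoids $i$-caps given $G_{S''}$. We cut it by $i$ without changing $S''$. In total the rank grows by $5$ and the size by at most $4$.
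\end{proof}

\paragraph{The final flat.} For a level $m$ and $j\in T$, let $\Delta_j$ be the first simplex, in a fixed order, that is spanned by vertices of the polytope $C_j^m(z)$ and contains $z$. If $m$ is fixed, then $\Delta_j$ depends only on $L_j$ and on the signs at $z$ of boundedly many affine functions determined by $L_j$. By the diagonal principle we can therefore choose the level $m$ with this property: for all $i,j,l$ as in Lemma~\ref{l:best}(iii), two copies given $G_{S-l}$ that lie in $A$ a.s.\ have the same $\Delta_j$. For each simplex we fix a list of at most $2d+1$ closed halfspaces whose intersection it is.

We have $\dim W_S\ge|R|-1\ge|T|-1$. Choose a flat $F$ of dimension $|T|-1$ with $z\in F\subseteq W_S$, as a function of $z$ and $W_S$. Move from $z$ along a line in $F$ until we are about to leave one of the simplices, say $\Delta_j$. We are then on the boundary $H_j$ of a listed halfspace of $\Delta_j$, and $H_j$ does not contain the line. Discard $\Delta_j$ and continue inside $F\cap H_j$ with the other simplices. After $|T|-1$ moves a single index $i\in T$ remains, and
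\[
F\cap\bigcap_{j\in T-i}H_j=\{v\}\qquad\text{with }v\in\Delta_i.
\]
Pass to a positive event $A'\subseteq A$ on which $i$ and the positions of the $H_j$ in their lists are fixed. Let $l$ free $i$.

On $A'$ the point $v$ is a function of $z$ and $L_{S-i}$, so it has $i$-cost $O(a)$ over $S$. It follows $z$ for $i$, so it avoids $i$-caps given $G_{S-l}$. It also lies in the flat
\[
W_{S-l}\cap\bigcap\{H_j\colon j\in T\setminus\{i,l\},\ i\notin D_j\}.
\]
This flat is a.s.\ the same for copies given $G_{S-l}$ that lie in $A'$. Its defining hyperplanes have independent normals. As $i$ is not popular, there are at least $|E\cap S|+|T|-\sqrt d-3$ of them. Hence the flat has dimension $O(a\sqrt d)$.

Lemma~\ref{l:radon} now gives a point that is not $i$-shallow. By Lemma~\ref{l:cost}(i), its $i$-cost is $O(a^2\sqrt d)=O(d^{5/6})$, which is less than $\alpha/2$. This contradicts Lemma~\ref{l:cost}(ii) and proves Theorem~\ref{t:depth}.\qed

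\section{Piercing the sets---proof of Theorem~\ref{t:hd}}

We prove a slightly more general statement.

\begin{theorem}
\label{t:beta}
Let $\FF$ be a finite family of convex sets in $\R^d$ and let $0<\beta\le1$. Suppose that for every probability distribution $w$ on $\FF$, a tuple of $d+1$ independent samples from $w$ has a common point with probability at least $\beta$. Then $\tau(\FF)\le c'_d\,\beta^{-3\alpha-3}$, where $\alpha=Cd^{5/6}$ and $c'_d$ depends only on $d$.
\end{theorem}

\begin{proof}
Put $B:=\max\{1/\beta,B_0(d)\}$. For every intersecting tuple choose a common point $x(K_0,\dots,K_d)$ that does not depend on the order of the sets. Let $\beta(w)\ge\beta$ be the probability in the hypothesis. For $K\in\FF$ define a measure supported in $K$ by
\[
\nu^w_K:=\frac1{\beta(w)}\sum w(K_1)\cdots w(K_d)\,\delta_{x(K,K_1,\dots,K_d)},
\]
where the sum runs over the $K_1,\dots,K_d$ that have a common point with $K$. This measure has mass at most $B$ and depends continuously on $w$.

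Consider the zero-sum game in which the minimizer picks $K\in\FF$, the maximizer picks $z\in\R^d$, and the payoff is $\depth(z,\nu_K^w)$. All the measures live on one finite set, so finitely many points $z$ suffice for all $w$ at once. The payoffs are continuous in $w$. Thus the optimal strategies of the minimizer form a correspondence with closed graph and nonempty convex values. By Kakutani's theorem, some $w$ is optimal in its own game.

Let $X$ be a tuple of independent samples from this $w$, conditioned on having a common point. Then~\eqref{e:density} holds, and by symmetry
\[
\EE\,\depth(z,\nu_{X_i})=\sum_Kw(K)\depth(z,\nu^w_K)
\]
for all $i$ and $z$. By Theorem~\ref{t:depth}, the value of the game is at least $B^{-\alpha}$. Let $\lambda$ be an optimal strategy of the maximizer, and put $\varepsilon:=B^{-\alpha-1}/2$. For every $K\in\FF$, the set
\[
Z_K:=\{z\colon\depth(z,\nu_K^w)\ge B^{-\alpha}/2\}
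\]
has $\lambda(Z_K)\ge\varepsilon$.

Take an $\varepsilon$-net for halfspaces with respect to the normalization of $\nu_K^w$, inside its support. Its size $t$ is at most $\varepsilon^{-1}\log\varepsilon^{-1}$ times a constant depending on $d$. The convex hull of this net lies in $K$ and contains $Z_K$. So every member of $\FF$ contains a polytope with at most $t$ vertices and $\lambda$-measure at least $\varepsilon$. The class of polytopes with at most $t$ vertices in $\R^d$ has VC-dimension at most $8d^2t\log_2t$~\cite{kupavskii20}. An $\varepsilon$-net for this class with respect to $\lambda$ is a transversal of $\FF$. Its size is at most $\varepsilon^{-3}$ times a constant depending on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hd}]
A family with the $(p,q)$-property has the $(p,d+1)$-property. Among any $dp$ samples from $w$, either $p$ are distinct or one is repeated $d+1$ times. In both cases some $d+1$ of the samples have a common point. Hence the hypothesis of Theorem~\ref{t:beta} holds with $\beta=(dp)^{-(d+1)}$. The resulting exponent of $p$ is $3(d+1)(\alpha+1)=O(d^{11/6})$.
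\end{proof}

\begin{thebibliography}{ABFK92}

\bibitem[ABFK92]{abfk92}
Noga Alon, Imre B\'ar\'any, Zolt\'an F\"uredi, and Daniel~J. Kleitman.
\newblock Point selections and weak $\varepsilon$-nets for convex hulls.
\newblock {\em Combin. Probab. Comput.}, 1(3):189--200, 1992.

\bibitem[AK92]{ak92}
Noga Alon and Daniel~J. Kleitman.
\newblock Piercing convex sets and the {H}adwiger--{D}ebrunner $(p,q)$-problem.
\newblock {\em Adv. Math.}, 96(1):103--112, 1992.

\bibitem[B{\'a}r82]{barany82}
Imre B\'ar\'any.
\newblock A generalization of {C}arath\'eodory's theorem.
\newblock {\em Discrete Math.}, 40:141--152, 1982.

\bibitem[BBZ26]{bbz26}
Sujoy Bhore, Reilly Browne, and Da~Wei Zheng.
\newblock Strong lower bounds for weak epsilon-nets.
\newblock {\em arXiv preprint arXiv:2610.40982}, 2026.

\bibitem[BK22]{bk22}
Imre B\'ar\'any and Gil Kalai.
\newblock Helly-type problems.
\newblock {\em Bull. Amer. Math. Soc.}, 59(4):471--502, 2022.

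\bibitem[CGH24]{cgh24}
Otfried Cheong, Xavier Goaoc, and Andreas~F. Holmsen.
\newblock Some new results on geometric transversals.
\newblock {\em Discrete Comput. Geom.}, 72(2):674--703, 2024.

\bibitem[CGS26]{cgs26}
Wenchong Chen, Gennian Ge, and Yang Shu.
\newblock Hadwiger--{D}ebrunner numbers from rainbow {T}ur\'an numbers and beyond.
\newblock {\em arXiv preprint arXiv:2611.19281}, 2026.

\bibitem[HD57]{hd57}
Hugo Hadwiger and Hans Debrunner.
\newblock \"{U}ber eine {V}ariante zum {H}ellyschen {S}atz.
\newblock {\em Arch. Math.}, 8:309--313, 1957.

\bibitem[Hru13]{hrushovski13}
Ehud Hrushovski.
\newblock On pseudo-finite dimensions.
\newblock {\em Notre Dame J. Form. Log.}, 54(3-4):463--495, 2013.

\bibitem[JT26]{jt26}
Haochi Jiang and Martin Tancer.
\newblock Non-acyclic spaces of line transversals.
\newblock {\em arXiv preprint arXiv:2606.23193}, 2026.

\bibitem[Kel26]{keller26}
Chaya Keller.
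\newblock Improved lower bound on the {H}adwiger--{D}ebrunner numbers.
\newblock {\em arXiv preprint arXiv:2611.29166}, 2026.

\bibitem[KS26]{ks26}
Chaya Keller and Shakhar Smorodinsky.
\newblock New quantitative bounds for the $(p,q)$-theorem for unions of convex sets.
\newblock {\em arXiv preprint arXiv:2608.13176}, 2026.

\bibitem[KST18]{kst18}
Chaya Keller, Shakhar Smorodinsky, and G\'abor Tardos.
\newblock Improved bounds on the {H}adwiger--{D}ebrunner numbers.
\newblock {\em Israel J. Math.}, 225(2):925--945, 2018.

\bibitem[Kup20]{kupavskii20}
Andrey Kupavskii.
\newblock The {VC}-dimension of $k$-vertex $d$-polytopes.
\newblock {\em Combinatorica}, 40(6):869--874, 2020.

\bibitem[Mat02]{matousek02}
Ji\v{r}\'i Matou\v{s}ek.
\newblock {\em Lectures on discrete geometry}, volume 212 of {\em Graduate Texts in Mathematics}.
\newblock Springer, New York, 2002.

\bibitem[P{\'o}r18]{por18}
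Attila P\'or.
\newblock Universality of vector sequences and universality of {T}verberg partitions.
\newblock {\em arXiv preprint arXiv:1805.07197}, 2018.

\bibitem[Rub21]{rubin21}
Natan Rubin.
\newblock Stronger bounds for weak epsilon-nets in higher dimensions.
\newblock {\em arXiv preprint arXiv:2104.12654}, 2021.

\bibitem[Tao06]{tao06}
Terence Tao.
\newblock Szemer\'edi's regularity lemma revisited.
\newblock {\em Contrib. Discrete Math.}, 1(1):8--28, 2006.

\end{thebibliography}

\end{document}
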